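\documentclass[a4paper,11pt]{article}

\usepackage{fullpage}
\usepackage{times}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\tp}{\mathrm{top}}
\newcommand{\bt}{\mathrm{bot}}

\title{\bf On the Query Complexity of EF1:\\ An $\widetilde{O}(n^{2.5})$ Bound for Monotone Utilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For $n$ agents with arbitrary monotone utilities over $m$ indivisible goods, envy cycle elimination uses $\Theta(nm)$ queries to find an allocation that is envy-free up to one good (EF1).
We show that a deterministic algorithm can find an EF1 allocation with $O(n^{2.5}\log^6 m)$ queries, and that $\Omega(n^2)$ queries are necessary when $m\ge 2n$, even with randomization.
This determines the query complexity of EF1 up to a factor of $O(\sqrt{n}\log^6 m)$.
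\end{abstract}

\section{Introduction}

When indivisible goods are divided among agents, the standard fairness requirement is \emph{envy-freeness up to one good (EF1)}.
The \emph{envy cycle elimination (ECE)} algorithm of \citet{LMMS04} meets this requirement for all monotone utilities.
Since such utilities are too large to write down, an algorithm has to learn about them by asking agents to evaluate bundles.
How many such queries does EF1 require?

With $n$ agents and $m$ goods, ECE makes $O(nm)$ queries \citep{OPS21}.
\citet{Suk26} recently implemented it in $O(nm)$ time, and proved that a deterministic algorithm needs $\Omega(nm)$ queries to find any allocation that ECE could output.
For $n<m<2n$, his lower bound applies to all EF1 allocations, so the answer in that range is $\Theta(n^2)$.
Much less is known for larger $m$.
\citet{OPS21} obtained bounds polylogarithmic in $m$ for two and three agents, and \citet{YS26} gave a nearly optimal comparison-based algorithm for identical utilities.
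For any number of agents with \emph{additive} utilities, \citet{LLTZ26} achieved $O(n^8\log m)$ queries and \citet{DI26} achieved $O(n^5\log^2 m)$ queries; the latter authors noted that broader classes of utilities would require new ideas.
For monotone utilities and general $n$, we are not aware of any published bound better than $O(nm)$.

In this paper, we show that $O(n^{2.5}\log^6 m)$ queries suffice for monotone utilities.
Compared with the best known bounds for additive utilities, this halves the exponent of $n$, at the cost of more logarithmic factors.
It also shows that EF1 is easier than ECE as soon as $m\ge n^{1.5+c}$ for a constant $c>0$.
Our algorithm is deterministic and only needs to compare bundles.
We do not know how to perform its computations between queries in polynomial time, but a simpler variant with $O(n^3\log^2 m)$ queries runs in time polynomial in $n$ and $\log m$.
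We also prove an $\Omega(n^2)$ lower bound for randomized algorithms.
A gap of $\sqrt n$, up to logarithmic factors, remains open.

Our algorithm takes the bundles to be prefixes of $n$ disjoint sequences of goods.
We view the choice of prefixes as a two-sided market whose stable solution yields an EF1 allocation and uses at most $2n$ agent--prefix pairs.
Any other solution of the part of the market queried so far is blocked by one of these pairs.
Searching for the blocking pair directly costs $n^2$ queries per step, which leads to the cubic bound.
To do better, we let the trial solution put weight on unqueried parts of the market, but only along \emph{expanders}.
Scarf's lemma then provides a trial solution that leaves only about $n^{1.5}$ places to search.
We prove that either one of these places contains a pair of the stable solution, or the trial solution is close to the stable solution at about $\sqrt n$ nodes of the market at once.
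Both outcomes give progress at an amortized cost of about $n^{1.5}$ queries.

The closest earlier approach is that of \citet{LLTZ26}, who also search over prefixes of fixed bundles and exploit a tree structure in the solution.
Our market is a stable allocation problem in the sense of \citet{BB02}, who showed that nondegenerate quotas make the solution unique; prefix lengths play the role of the salaries of \citet{CK81}.
Measuring progress by the elements of a small unknown basis that violate a trial solution is an idea of \citet{Cla95}.
We credit other standard tools where we use them.

\section{Preliminaries}

There is a set $N=\{1,\dots,n\}$ of agents and a set $M$ of $m$ goods, where $m>n\ge 2$.
Agent $i$ has a utility function $u_i:2^M\to\mathbb{R}_{\ge0}$ that is \emph{monotone}, meaning that $u_i(S)\le u_i(S')$ whenever $S\subseteq S'$.
A \emph{query} specifies an agent $i$ and a set $S\subseteq M$, and returns $u_i(S)$.
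An \emph{allocation} is a tuple $(A_1,\dots,A_n)$ of disjoint subsets of $M$, and it is \emph{complete} if these sets cover $M$.
It is \emph{EF1} if, for all agents $i,j$ with $A_j\ne\emptyset$, some $g\in A_j$ satisfies $u_i(A_i)\ge u_i(A_j\setminus\{g\})$.

We use two known results.
First, ECE extends any EF1 allocation to a complete EF1 allocation \citep{LMMS04}.
If $r$ goods are unallocated, this takes at most $n^2+nr$ queries, since each insertion changes only one bundle.
The second result is the lemma of \citet{Sca67}, in the form used by \citet{NV18}.

\begin{lemma}[Scarf]
\label{lem:scarf}
Let $Q$ be a nonnegative matrix with no zero column, and let $q$ be a positive vector indexed by its rows.
Suppose that each row $v$ strictly ranks the columns $j$ with $Q_{vj}>0$.
Then there is a vertex $\alpha$ of the polytope $\{\alpha\ge0: Q\alpha\le q\}$ with the following property.
For every column $j$, there is a row $v$ such that $Q_{vj}>0$, $(Q\alpha)_v=q_v$, and $v$ ranks every column $j'$ with $Q_{vj'}\alpha_{j'}>0$ at least as high as $j$.
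\end{lemma}

Throughout the paper, we set
\[
\lambda=\lceil\log_2(m+2)\rceil \qquad\text{and}\qquad k=\lceil\sqrt n\,\rceil\,\lambda .
\]

\section{Algorithm}

This section is devoted to our main result.

\begin{theorem}
\label{thm:main}
For monotone utilities, a complete EF1 allocation can be found deterministically with $O(n^{2.5}\log^6 m)$ queries.
\end{theorem}

The proof rests on three lemmas.
The first describes stable solutions of our market, the second constructs trial solutions from partial information, and the third compares the two.

\subsection{The Market}

We keep $n$ disjoint sequences of goods, called \emph{chains}; the remaining goods form the \emph{pool}.
Chain $b$ has length $\ell_b$, and $C_b[t]$ denotes the set of its first $t$ goods.
The agents and the chains are the $2n$ \emph{nodes} of a bipartite multigraph.
For each agent $i$, chain $b$, and $t\in\{0,\dots,\ell_b\}$, there is an edge $(i,b,t)$ between $i$ and $b$, called an \emph{offer}.
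The offers between $i$ and $b$, in order of $t$, form a \emph{line}.
Chain $b$ also has a \emph{spare edge}, which has no second endpoint and is denoted by $(n+1,b,\ell_b)$.
The last coordinate of an offer or a spare edge is its \emph{level}.

Each node $v$ has a strict ranking $\succ_v$ of its edges.
Agent $i$ prefers offers $(i,b,t)$ with lexicographically larger $(u_i(C_b[t]),t,b)$.
Chain $b$ prefers edges $(i,b,t)$ with lexicographically smaller $(t,i)$, so its spare edge is its worst edge.
By monotonicity, the two endpoints of a line rank its offers in opposite orders.
Appending goods to the chains preserves all existing offers, and the same rules compare old edges with new ones.

A \emph{weighting} $x$ assigns nonnegative weights to the edges so that the total weight is $1$ at every agent and $1+\frac1{2n}$ at every chain.
We call these totals the \emph{quotas}.
Note that the spare edges carry total weight $1/2$.
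We say that $x$ \emph{uses} an edge $e$ if $x(e)>0$.
The \emph{cutoff} $c_x(v)$ is the worst edge at $v$, according to $\succ_v$, that $x$ uses.
An edge with two endpoints \emph{blocks} $x$ if both endpoints strictly prefer it to their cutoffs.
A weighting of the offers and spare edges is \emph{stable} if no offer blocks it.

\begin{lemma}
\label{lem:stable}
Let $x$ be a stable weighting.
\begin{enumerate}[label=(\alph*)]
\item At most $2n$ offers are used by $x$.
\item Let $P$ be a set of nodes such that, for every $v\in P$, the cutoff $c_x(v)$ is an offer with both endpoints in $P$. Then $P=\emptyset$.
\item Let $t_b$ be the level of $c_x(b)$. Given $x$, we can find without queries an EF1 allocation of at least $\sum_b t_b-n$ goods.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A used offer is weakly preferred to the cutoff by both endpoints.
Since it does not block $x$, it is the cutoff of one of them.

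(b) Take $P$ to be a maximal set with this property.
If a used offer had exactly one endpoint in $P$, it would be the cutoff of its other endpoint, and we could add that endpoint to $P$.
Moreover, no chain in $P$ has a used spare edge, as that edge would be its cutoff.
Hence, the agents in $P$ and the chains in $P$ have the same total quota.
If $P$ contains $s$ chains, then $s(1+\frac1{2n})$ is an integer.
Since $s\le n$, we get $s=0$, and so $P=\emptyset$.

(c) If used offers join a set $S$ of agents to exactly $s$ chains, then $|S|\le s(1+\frac1{2n})\le s+\frac12$, so $|S|\le s$.
By Hall's theorem, the used offers contain a perfect matching.
For each offer $(i,b,t)$ in this matching, let $A_i=C_b[t]$.

If $t\ge1$, then for every agent $j$, chain $b$ strictly prefers $(j,b,t-1)$ to its cutoff.
By stability, $(j,b,t-1)\preceq_j c_x(j)$, and so $u_j(C_b[t-1])\le u_j(A_j)$.
Thus, the allocation is EF1.
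Finally, $t\ge t_b-1$, since otherwise $(i,b,t+1)$ would block $x$.
\end{proof}

\subsection{Trial Weightings}

To \emph{query} an offer $(i,b,t)$ is to ask for $u_i(C_b[t])$; the offer then becomes \emph{known}.
The first and last offers of every line will always be known.
A \emph{gap} is a maximal nonempty run of consecutive unknown offers on a line.

We regard each gap $e$ as an additional edge between the endpoints of its line, and allow weightings to use it.
The gap lies between two known offers.
For an endpoint $v$, let $\tp_v(e)$ be the one that $v$ prefers, and let $\bt_v(e)$ be the other.
If $w$ is the other endpoint, then $\tp_v(e)=\bt_w(e)$.
Node $v$ ranks $e$ optimistically: below $\tp_v(e)$, but above every other edge that is below $\tp_v(e)$.
In particular, both endpoints prefer a gap to every offer in it, and the rankings of known offers and gaps can be determined without further queries.
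The \emph{span} of $e$ at $v$ is the set of all offers $f$ at $v$, on any line, with $\bt_v(e)\preceq_v f\preceq_v\tp_v(e)$.

Let $E$ be a nonempty set of gaps, at most one from each line, and let $V$ be the set of their endpoints.
We call $E$ an \emph{expander} if every nonempty $S\subseteq V$ with $|S|\le|V|/2$ is joined to $V\setminus S$ by more than $2k|S|$ gaps of $E$.
Taking $S$ to be a single agent shows that $V$ then contains more than $2k$ chains.
A weighting is \emph{admissible} if its restriction to the gaps is a nonnegative linear combination of indicator vectors of expanders.
In particular, a weighting that uses no gap is admissible.

A \emph{trial weighting} is an admissible weighting that uses no unknown offer and is not blocked by any known offer.

\begin{lemma}
\label{lem:trial}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item A trial weighting is blocked by at most one gap on each line. At each node, the spans of the gaps that it uses have an offer in common.
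\item A trial weighting that uses no gap can be found without queries, in time polynomial in $n$ and the number of known offers.
\item A trial weighting that is blocked by at most $4kn\log_2(2n)$ gaps can be found without queries.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z$ be a trial weighting.
Given two gaps on a line, consider a known offer between them.
The agent prefers it to the earlier gap, and the chain prefers it to the later gap.
If both gaps blocked $z$, so would this offer.

Next, let $e$ be a used gap with endpoints $v$ and $w$.
Node $w$ strictly prefers the known offer $\tp_w(e)=\bt_v(e)$ to its cutoff.
Since this offer does not block $z$, we have
\[
\bt_v(e)\preceq_v c_z(v)\preceq_v e\prec_v\tp_v(e).
\]
Hence, the best of the offers $\bt_v(e)$, over all used gaps $e$ at $v$, lies in all of their spans.

(b) We apply deferred acceptance \citep{GS62}.
Each chain places $2n+1$ tokens, each of weight $\frac1{2n}$, on its best known offer.
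While some agent has more than $2n$ tokens on her offers, she rejects one token from the worst occupied offer.
This token moves to the next known offer in the ranking of its chain, or to the spare edge if there is none.
Each token moves at most once per known offer, so the process takes polynomial time.

Once an agent has rejected a token from an offer $f$, she always has at least $2n$ tokens on offers that she weakly prefers to $f$.
There are more than $2n^2$ tokens, so some token ends on a spare edge after being rejected by every agent.
Every agent therefore ends with exactly $2n$ tokens, and we obtain a weighting.
If a chain strictly prefers a known offer $f$ to its cutoff, then a token was rejected from $f$, so $f$ does not block the weighting.

(c) We apply Lemma~\ref{lem:scarf} with one row for each node, and with the quotas as $q$.
The columns are the expanders and the singleton sets of known offers.
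The entry in row $v$ and column $E$ is the number of edges of $E$ at $v$.
Row $v$ ranks columns by their worst edge at $v$, with ties broken arbitrarily.
We find the vector $\alpha$ by enumerating vertices, set $z=\sum_E\alpha_E\mathbf{1}_E$, and put the unfilled part of each chain's quota on its spare edge.

The chains have a larger total quota than the agents, so the row of some chain $b$ is not tight.
Applying the property in Lemma~\ref{lem:scarf} to the column $\{(i,b,0)\}$ shows that the row of every agent $i$ is tight.
Thus, $z$ is an admissible weighting.

Now, take any column $E$.
Let $v$ be the row that Lemma~\ref{lem:scarf} provides for it, and let $e$ be the worst edge of $E$ at $v$.
Since row $v$ is tight, $z$ uses no spare edge at $v$, so every used edge at $v$ belongs to a column ranked at least as high as $E$.
It follows that $e\preceq_v c_z(v)$, and $e$ does not block $z$.
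Hence, $z$ is a trial weighting, and no expander consists entirely of blocking gaps.

By (a), the blocking gaps form a simple graph.
We claim that if such a graph has $h$ vertices and contains no expander, then it has at most $2kh\log_2h$ edges; this is the usual recursive cutting argument \citep{KVV04}.
We use induction on $h$, and may assume that there is at least one edge and no isolated vertex.
Since the graph is not itself an expander, some set of $s$ vertices, where $1\le s\le h/2$, is left by at most $2ks$ edges.
The number of edges is therefore at most
\[
2ks+2ks\log_2 s+2k(h-s)\log_2(h-s)\le 2kh\log_2h .
\]
Taking $h=2n$ completes the proof.
\end{proof}

Applying part (b) with all offers regarded as known shows that a stable weighting always exists.

\subsection{Comparing Two Weightings}

Our algorithm lengthens the chains as it runs, so we need to compare weightings of different chains.
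Fix the \emph{current chains}, together with their known offers, and let the \emph{final chains} be obtained by appending zero or more goods to each of them.
Offers of the current chains are called \emph{current}; spans contain only current offers.
Let $z$ be an admissible weighting of the current chains, and let $x$ be a stable weighting of the final chains.
We say that a node $v$ is \emph{close} if the span at $v$ of some gap used by $z$ contains an offer used by $x$.

\begin{lemma}
\label{lem:compare}
Suppose that no current offer used by $x$ blocks $z$, and that at most $k$ nodes are close.
\begin{enumerate}[label=(\alph*)]
\item For every chain $b$, the level of $c_x(b)$ is at least the level of $c_z(b)$.
\item If the current chains equal the final chains, then $z=x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $x$ and $z$ by zero to a common set of edges, and let $\delta=z-x$.
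The values of $\delta$ sum to zero at every node.

We begin with an observation.
Suppose that a gap $e$ is used by $z$ and blocks $x$, and let $v,w$ be its endpoints in either order.
Node $w$ strictly prefers the offer $\tp_w(e)=\bt_v(e)$ to $c_x(w)$.
Since $x$ is stable, we obtain
\begin{equation}
\label{eq:between}
\bt_v(e)\preceq_v c_x(v)\prec_v e .
\end{equation}
If $v$ is a chain, \eqref{eq:between} forces $c_x(v)$ to be a current offer, so $v$ is close.
If the current chains are final, the agent of $e$ is close as well.

Let $X$ be the set of chains; if the current chains are final, we also allow $X$ to be the set of agents.
Let $P^+$ be the set of nodes $v\in X$ that have an edge $e$ with $\delta(e)>0$ and $e\preceq_v c_x(v)$.
Our goal is to show that $P^+$ is empty.

Call an edge $f$ at a node $v\in P^+$ a \emph{link} if $x(f)>0$ and $\delta(f)\le0$.
With $e$ as in the definition of $P^+$, we have $f\ne e$ and $f\succeq_v c_x(v)\succeq_v e\succeq_v c_z(v)$, so $f\succ_v c_z(v)$.
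Every link is a current offer: if $v$ is a chain, this follows from $f\succ_v c_z(v)$, and otherwise all offers are current.
By assumption, $f$ does not block $z$.
Its other endpoint $w$ therefore satisfies
\begin{equation}
\label{eq:link}
c_x(w)\preceq_w f\preceq_w c_z(w).
\end{equation}
Let $P^-$ be the set of these other endpoints of links, and let $P=P^+\cup P^-$.
For an edge $e$, let $\chi(e)\in\{-1,0,1\}$ be its number of endpoints in $P^+$ minus its number of endpoints in $P^-$.
Thus, $\chi(e)\ne0$ precisely when $e$ has exactly one endpoint in $P$.
Since $\delta$ sums to zero at every node,
\begin{equation}
\label{eq:balance}
\sum_e\chi(e)\,\delta(e)=0 .
\end{equation}

Let us see which terms of this sum can be negative.
An edge with $\delta(e)<0$ and an endpoint in $P^+$ is a link, so it has $\chi(e)=0$.
Hence, a negative term must have $\delta(e)>0$ and $\chi(e)=-1$.
Let $w\in P^-$ be an endpoint of such an edge $e$, and let $f$ be a link at $w$.
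Since $z$ uses $e$ and $e\ne f$, \eqref{eq:link} gives
\begin{equation}
\label{eq:negative}
c_x(w)\preceq_w f\prec_w e .
\end{equation}
As $f$ is a current offer, $e$ is not a spare edge.
Its other endpoint $v$ lies in $X\setminus P^+$, which means that $e\succ_v c_x(v)$.
Thus, $e$ blocks $x$, and so it is a gap.
Both of its endpoints are close.
Indeed, $v$ is close by our observation, while \eqref{eq:between} and \eqref{eq:negative} show that $f$ lies in the span of $e$ at $w$.
We conclude that negative terms come only from gaps between two close nodes.

Write the restriction of $z$ to the gaps as $\sum_E\alpha_E\mathbf{1}_E$, where each $E$ is an expander and $\alpha_E>0$.
Since $x$ uses no gap, the gaps contribute $\sum_E\alpha_E\sum_{e\in E}\chi(e)$ to \eqref{eq:balance}.
Suppose that $\chi$ is not identically zero on one of these expanders $E$.
Then $P$ divides the endpoints of $E$ into two nonempty parts; let $S$ be a smaller part.
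More than $2k|S|$ gaps of $E$ leave $S$, and these are exactly the gaps of $E$ with $\chi(e)\ne0$.
Each gap of $E$ with $\chi(e)=-1$ joins a node in $S$ to a close node, so there are at most $k|S|$ such gaps.
It follows that $\sum_{e\in E}\chi(e)>0$.

We have shown that every offer, spare edge, and expander makes a nonnegative contribution to \eqref{eq:balance}.
All contributions must therefore be zero, which means that
\begin{equation}
\label{eq:closed}
\text{no edge $e$ with $\delta(e)\ne0$ has exactly one endpoint in $P$.}
\end{equation}

We can now verify the hypothesis of Lemma~\ref{lem:stable}(b).
Let $v\in P$ and $e=c_x(v)$.
If $\delta(e)\ne0$, then $e$ is an offer with both endpoints in $P$, by \eqref{eq:closed}.
Suppose that $\delta(e)=0$.
If $v\in P^+$, then $e$ is a link.
If $v\in P^-$, then $e\succeq_v c_z(v)$ because $z$ uses $e$, and \eqref{eq:link} again shows that $e$ is a link.
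Every link is an offer with both endpoints in $P$, so Lemma~\ref{lem:stable}(b) yields $P=\emptyset$.
In other words,
\begin{equation}
\label{eq:final}
e\succ_v c_x(v)\quad\text{for every $v\in X$ and every edge $e$ at $v$ with $\delta(e)>0$.}
\end{equation}

For (a), let $e=c_z(b)$.
If $\delta(e)>0$, then $e\succ_b c_x(b)$ by \eqref{eq:final}.
Otherwise $x$ uses $e$, so $e\succeq_b c_x(b)$.
Since chains prefer lower levels, (a) follows.

For (b), statement \eqref{eq:final} holds for both choices of $X$.
Suppose that $\delta(e)>0$ for some edge $e$.
It cannot be a spare edge, which is the worst edge of its chain, and it cannot be an offer, since $x$ is stable.
Hence, it belongs to an expander $E$ with $\alpha_E>0$.
By \eqref{eq:final}, every gap of $E$ blocks $x$.
Our observation then shows that more than $2k$ chains are close, a contradiction.
Therefore $\delta\le0$, and since $\delta$ sums to zero at every node, $z=x$.
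\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T=54n\lambda^2$.
We present the algorithm, show that it is correct, and count its queries.

\medskip

\underline{Description}:
The algorithm runs in phases.
Between phases, it holds a stable weighting in which the cutoff of every chain $b$ has level $\ell_b$.
Initially, all chains are empty; we query their $n^2$ offers and obtain such a weighting from Lemma~\ref{lem:trial}(b).
As long as the pool has at least $T$ goods, we run another phase.
Afterwards, we apply Lemma~\ref{lem:stable}(c) and complete the resulting allocation with ECE.

Consider a phase that starts with $r\ge T$ goods in the pool.
We query the first and last offers of every line, and regard all other offers as unknown.
During the phase, each node marks some of its known offers as \emph{pivots}.
The pivots of a node cut its ranking into open intervals, called \emph{cells}.
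Each cell has a counter that starts at zero.
There are initially no pivots, and at the start of every round below we have the following invariant:
\begin{center}
for every node $v$, no pivot of $v$ lies in the span of a gap at $v$.
\end{center}
Thus, each span lies within one cell.
In particular, we can tell which cell contains any given offer, even if the offer is unknown.

The offers present at the start of the phase form \emph{generation} $1$.
Each time that we append goods to a chain, the new offers form the next generation.
We group generations by the logarithmic method of \citet{BS80}.
If there are currently $g$ generations, write $g$ as a sum of distinct powers of two in decreasing order, and cut the list $1,\dots,g$ into consecutive intervals of these lengths.
The offers of the generations in one interval form a \emph{batch}.
We will always have $g\le T+1\le m+1<2^\lambda$.
Hence, there are at most $\lambda$ batches at any time.
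An offer also belongs to at most $\lambda$ different batches over the phase, since it belongs to at most one for each interval length.

The phase consists of $2T$ rounds, each with the following steps.
\begin{enumerate}
\item Compute a trial weighting $z$ as in Lemma~\ref{lem:trial}(c).

\item For each node at which $z$ uses a gap, increment the counter of the cell that contains the spans of its used gaps.
This is a single cell, by Lemma~\ref{lem:trial}(a) and the invariant.

\item Query a middle offer of every gap that blocks $z$.

\item \emph{Split} every cell whose counter has reached $k$, as follows.
Let $v$ be the node of the cell.
For each batch that has $\nu\ge1$ offers in the cell, find one of these offers such that at most $3\nu/4$ of them are strictly better and at most $3\nu/4$ are strictly worse for $v$.
Then make all the offers found pivots of $v$.

We find such an offer with at most $n$ queries by taking a weighted median of medians \citep{JM78}.
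On each line that contains some of the $\nu$ offers, query a median of those offers, and give it a weight equal to their number.
Choose a weighted median of the queried offers under $\succ_v$.
At least $\nu/4$ of the offers are weakly better than the chosen one, and at least $\nu/4$ are weakly worse.

\item If this is one of the first $T$ rounds, choose a chain whose spare edge is used by $z$.
Append to it a \emph{packet} of $\lfloor r/T\rfloor$ goods from the pool, and query the new last offer of each of its lines.

\item While the span of some gap at some node contains a pivot of that node, query a middle offer of the gap.
This restores the invariant.
\end{enumerate}
After the last round, compute a trial weighting $z^*$ that uses no gap, as in Lemma~\ref{lem:trial}(b).
Truncate each chain $b$ to the level of $c_{z^*}(b)$, and return the removed goods to the pool.
The weighting held for the next phase is $z^*$.

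\medskip

\underline{Correctness}:
Fix a phase.
Let the final chains be the chains after round $T$, and let $x$ be a stable weighting of them.
Call a round \emph{bad} if, in Step~1, some current offer used by $x$ blocks $z$, or more than $k$ nodes are close.
Call it \emph{good} otherwise.
We claim that at most $26n\lambda^2$ rounds are bad.

Suppose that a current offer $f$ used by $x$ blocks $z$.
Then $f$ is unknown, and the gap containing it also blocks $z$.
Step~3 either makes $f$ known or at least halves the size of its gap.
Gaps have fewer than $2^\lambda$ offers and never grow, so this happens at most $\lambda$ times for each $f$.
By Lemma~\ref{lem:stable}(a), there are at most $2n\lambda$ bad rounds of the first kind.

Next, whenever a node $v$ is close, Step~2 increments the counter of a cell of $v$ that contains a current offer $f$ used by $x$.
Charge this increment to the pair $(v,f)$; there are at most $4n$ such pairs.
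Fix one of them, as well as a batch $D$ containing $f$.
The number of offers of $D$ in the cell of $v$ containing $f$ is at most $n(m+1)<4^\lambda$, and it never increases.
If this cell is split while $D$ is a batch, then either $f$ becomes a pivot of $v$, in which case the pair is never charged again, or this number falls to at most $3/4$ of its value.
Since $(4/3)^5>4$, there are at most $5\lambda$ such splits for $D$.
Over all batches, the cell containing $f$ is split at most $5\lambda^2$ times after $f$ is created.
The pair is therefore charged at most $k(5\lambda^2+1)\le 6k\lambda^2$ times.
Each bad round of the second kind makes more than $k$ charges, so there are at most $24n\lambda^2$ such rounds.
This proves the claim.

In particular, one of the last $T$ rounds is good.
In that round, Lemma~\ref{lem:compare}(b) gives $z=x$, so all offers used by $x$ are known from then on.
None of them blocks $z^*$, and no node is close with respect to $z^*$, which uses no gap.
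A second application of Lemma~\ref{lem:compare}(b) gives $z^*=x$.
Truncation removes no edge used by $x$.
Hence, $z^*$ is a stable weighting of the truncated chains, and its cutoffs have the required levels.

We now show that the pool shrinks.
Apply Lemma~\ref{lem:compare}(a) to the chains and the stable weighting held at the start of the phase; its hypotheses hold because this weighting uses no gap and no offer of those chains blocks it.
We find that every good that was in a chain at the start survives the truncation.
Next, consider a good round in which chain $b$ receives a packet.
In that round, $c_z(b)$ is the spare edge of $b$.
By Lemma~\ref{lem:compare}(a), all goods that were in $b$ before this packet survive.
Thus, all packets appended in good rounds survive, except possibly the last such packet of each chain.
The number of surviving packets is at least $T-26n\lambda^2-n\ge T/2$, and each has $\lfloor r/T\rfloor\ge r/(2T)$ goods.
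The phase therefore ends with at most $3r/4$ goods in the pool.

It follows that there are $O(\lambda)$ phases.
After the last one, Lemma~\ref{lem:stable}(c) yields an EF1 allocation with fewer than $T+n$ unallocated goods, and ECE turns it into a complete EF1 allocation.

\medskip

\underline{Number of queries}:
Consider one phase.
The initial queries and Step~5 take $O(nT)$ queries in total.
By Lemma~\ref{lem:trial}(c), Step~3 takes $O(T\cdot kn\lambda)=O(n^{2.5}\lambda^4)$ queries in total.

Each node receives at most one increment per round, so it undergoes at most $2T/k$ splits.
It therefore has at most $p=2T\lambda/k=O(\sqrt n\,\lambda^2)$ pivots, and Step~4 takes at most $2n^2p$ queries in total.

For Step~6, define a \emph{conflict} to consist of a node, one of its pivots, and a gap whose span at that node contains the pivot.
At a given node, the spans of two gaps on the same line can only meet in an offer that bounds both gaps.
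Consequently, when an offer in a gap is queried, each conflict of that gap passes to at most one of the two resulting pieces.
If a middle offer is queried, the pieces have at most half the size.
Each conflict thus accounts for at most $\lambda$ queries in Step~6.
A new pivot creates at most $2n$ conflicts, two for each line at its node.
A packet creates at most one gap on each of $n$ lines, and hence at most $2np$ conflicts.
Step~6 therefore takes at most
\[
(2np\cdot 2n+T\cdot 2np)\,\lambda=O(n^{2.5}\lambda^5)
\]
queries in total.

Summing over the $O(\lambda)$ phases, and adding the $O(nT)$ queries of ECE, gives $O(n^{2.5}\lambda^6)$ queries.
\end{proof}

The algorithm uses the answers only to compare bundles for the same agent.
By keeping each agent's queried bundles in sorted order, we can therefore run it with $O(n^{2.5}\log^7m)$ queries that merely ask whether an agent weakly prefers one bundle to another.

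The only computationally demanding step is the application of Scarf's lemma.
Dropping it costs a factor of about $\sqrt n$ in the number of queries.

\begin{theorem}
\label{thm:time}
For monotone utilities, a complete EF1 allocation can be found deterministically with $O(n^3\log^2m)$ queries.
If bundles are represented as unions of intervals in a fixed order of the goods, the running time is polynomial in $n$ and $\log m$.
\end{theorem}

\begin{proof}
Set $T=6n\lambda$, use Lemma~\ref{lem:trial}(b) in Step~1, and omit Steps~2, 4, and~6.
No gap is ever used, so no node is close, and at most $2n\lambda$ rounds of a phase are bad.
Since $T-2n\lambda-n\ge T/2$, the proof of correctness carries over.
By Lemma~\ref{lem:trial}(a), each round makes $O(n^2)$ queries, and there are $O(n\lambda^2)$ rounds overall.
Forming a packet, truncating a chain, or inserting a good creates $O(1)$ new interval endpoints.
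All bundles thus have descriptions of size polynomial in $n$ and $\lambda$, and the time bound follows from Lemma~\ref{lem:trial}(b).
\end{proof}

\section{Lower Bound}

By adding worthless goods to the construction of \citet{Suk26}, one sees that deterministic algorithms need $\Omega(n^2)$ queries for every $m>n$.
We use his idea of hiding information in small sets of active goods to show that randomization does not remove this barrier.

\begin{theorem}
\label{thm:lower}
Let $m\ge 2n$.
A randomized algorithm that finds a complete EF1 allocation with probability at least $1/2$ for all monotone utilities must make $\Omega(n^2)$ queries in the worst case.
\end{theorem}

\begin{proof}
Assume that $n$ is sufficiently large, and fix a set $H$ of $2n$ \emph{active} goods.
Make each pair $(i,g)\in N\times H$ \emph{special} independently with probability $\rho=4/n$; in that case, we also say that $g$ is special for $i$.
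Let $u_i(S)=\max\{|S\cap H|,\,5/2\}$ if $S$ contains a good that is special for $i$, and $u_i(S)=|S\cap H|$ otherwise.
These utilities are monotone.
By averaging, it suffices to show that a deterministic algorithm that makes at most $n^2/1000$ queries and outputs a complete allocation succeeds with probability less than $1/2$.

A query on a set with at least three active goods reveals nothing.
For any other query $u_i(S)$, we let the algorithm \emph{inspect} the at most two pairs $(i,g)$ with $g\in S\cap H$, that is, we reveal whether they are special.
At most $n^2/500$ pairs are inspected, so the expected number of special pairs among them is at most $n/125$.
By Markov's inequality, this number exceeds $n/20$ with probability at most $0.16$.

Condition on a sequence of answers for which the number is at most $n/20$.
This fixes the output, and the uninspected pairs remain independent.
Call an agent \emph{uninformed} if at most $n/10$ of her pairs were inspected and none of them was special.
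At least $n-n/50-n/20\ge0.9n$ agents are uninformed.

Suppose first that some uninformed agent receives at most one active good.
Another agent then receives at least three, and that bundle is worth at least $2$ after any good is removed.
The allocation can only be EF1 if the first agent holds a good that is special for her, which has probability at most $\rho\le0.01$.

Otherwise, let $J$ be the set of uninformed agents who receive exactly two active goods.
The other uninformed agents receive at least three, so $2|J|+3(0.9n-|J|)\le 2n$, that is, $|J|\ge0.7n$.
Fix $i\in J$.
For at least $0.7n-1-0.1n\ge n/2$ other agents in $J$, neither of their active goods was inspected for $i$.
Suppose that both active goods of one such agent are special for $i$, and that neither of $i$'s own active goods is.
Then $i$ has utility $2$, but values the other bundle at $5/2$ after any good is removed, so EF1 fails.
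This event has probability at least
\[
(1-\rho)^2\bigl(1-(1-\rho^2)^{n/2}\bigr)\ge 7/n ,
\]
and the events for different $i\in J$ are independent.
The allocation is thus EF1 with probability at most $(1-7/n)^{0.7n}\le e^{-4.9}<0.01$.

Overall, the algorithm succeeds with probability at most $0.16+0.01<1/2$.
\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:lower} show that, among algorithms whose number of queries is polylogarithmic in $m$, the best possible exponent of $n$ lies between $2$ and $2.5$.

\end{document}
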